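# Chern positivity fails for the Thom polynomials of Morin singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rimányi conjectured in 2001 that the Thom polynomials of the Morin singularities $A_d$ are nonnegative combinations of Chern monomials. We disprove this. For every sufficiently large $d$ and every relative dimension $\ell\ge1$, the Thom polynomial of $A_d$ has a negative coefficient. Positivity would bound the growth in $d$ of certain intersection numbers, and we show that the bound fails on the compactified Jacobians of curves of genus 12.

## 1. Introduction

A germ $(\mathbb C^n,0)\to(\mathbb C^{n+\ell},0)$, with $\ell\ge0$, has the Morin singularity $A_d$ if its local algebra is $\mathbb C[t]/(t^{d+1})$. For a generic map $f:X\to Y$, the class of the closure of the $A_d$-locus is a universal polynomial $\mathrm{Tp}_d^\ell$ of degree $d(\ell+1)$ in the classes $c_i=c_i(f^*TY-TX)$. For example,
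$$\mathrm{Tp}_3^0=c_1^3+3c_1c_2+2c_3,\qquad \mathrm{Tp}_2^1=c_2^2+c_1c_3+2c_4 .$$

Pragacz [P] observed that the known Thom polynomials are nonnegative in the Schur basis, and Pragacz and Weber [PW] proved this in general. For Morin singularities a much stronger property has been expected.

**Conjecture** (Rimányi [R]; see [FR, §13]). For all $d$ and $\ell$, every coefficient of $\mathrm{Tp}_d^\ell$ in the basis of Chern monomials is nonnegative.

For all $\ell$, the conjecture holds when $d\le4$, by work of Thom, Porteous, Ronga, Bérczi–Fehér–Rimányi [BFR] and Bérczi–Szenes [BS]. It also holds for the polynomials with $\ell=0$ and $d\le8$ computed in [R]. The residue formula of [BS] applies to every $d$, but it contains a polynomial that is known only for small $d$. Bérczi [B] derived a polynomial degree bound in the Green–Griffiths–Lang conjecture from a strengthened form of the conjecture. I know of no earlier counterexample to the conjecture as stated above.

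Define the *excess* of a monomial $c_{i_1}\cdots c_{i_k}$ in $\mathrm{Tp}_d^\ell$ to be $\sum_j\max(i_j-\ell-1,0)$.

**Theorem 1.** *There is an integer $d_0$ such that, for all $d\ge d_0$ and all $\ell\ge1$, some Chern monomial of excess at most $13$ has coefficient less than $-d$ in $\mathrm{Tp}_d^\ell$. In particular, Rimányi's conjecture is false.*

The proof gives no value for $d_0$, and it leaves the case $\ell=0$ open.

**Outline.** On a smooth curve, the subscheme of type $A_d$ at a point $p$ is the divisor $(d+1)p$. So $\mathrm{Tp}_d^\ell$ controls the multiples of the Abel–Jacobi section in a versal family of curves. Positivity would force a certain class on the moduli of genus 12 curves to be $O(d^{23})$ (§§2–3). We compute the $d^{24}$ term of this class by equidistribution (§4). That term is supported on curves with a singularity cut out by three quadrics in $\mathbb C^4$, where the compactified Jacobian is too large (§5). Sections 6 and 7 show that the term is nonzero.

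Several tools are borrowed. The curvilinear model in §2 is standard [BS, FR]. The use of punctual Hilbert schemes to produce large compactified Jacobians comes from [AIK]. The twisting construction in §6 is the one used to resolve the Abel–Jacobi map in [H].

We work over $\mathbb C$. Cohomology has real coefficients and Chow groups have rational coefficients. Implied constants never depend on $d$.

## 2. Positivity implies a growth bound

Call $d$ *tame* if, for some $\ell\ge1$, all coefficients of excess at most 13 in $\mathrm{Tp}_d^\ell$ are at least $-d$. We must show that only finitely many $d$ are tame.

Let $V=\mathbb C^n$ and let $\mathfrak m$ be the maximal ideal at the origin. Let $\mathcal C_d$ be the closure, in the punctual Hilbert scheme, of the set of ideals $I$ with quotient isomorphic to $\mathbb C[t]/(t^{d+1})$. It carries the rank $d$ bundle $N=\mathfrak m/I$. For a vector space $W$, put
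$$\mathcal Z(W)=\{(I,f)\in\mathcal C_d\times(\mathfrak m/\mathfrak m^{d+1}\otimes W): f\in I\otimes W\}.$$
This is a vector bundle over $\mathcal C_d$, cut out by a regular section of $N\otimes W$.

If $\dim W=n+\ell$, a general $f\in I\otimes W$ generates a general $I$. So $\mathcal Z(W)$ maps birationally onto the closure of the $A_d$-locus, and in equivariant cohomology
$$\mathrm{Tp}_d^\ell\big(c(W-V)\big)=\int_{\mathcal C_d}e(N\otimes W).\tag{2.1}$$
If $\dim W=n-1$, then $\mathcal Z(W)$ maps birationally onto the whole jet space, since a general $f$ defines a smooth curve.

For a bundle $E$ with Chern roots $x_i$, define classes $m_{a,b}(E)$ by
$$\Phi(E;s,r)=\prod_i(1+sx_i+rx_i^2)=\sum_{a,b}m_{a,b}(E)\,r^as^b .$$
Thus $m_{a,b}$ is the monomial symmetric function of the partition $(2^a1^b)$. We extend $\Phi$ multiplicatively to virtual bundles.

**Lemma 2.** *Let $d\ge13$ be tame, $\dim W=n-1$ and $2a+b\le13$. Then $\int_{\mathcal C_d}e(N\otimes W)\,m_{a,b}(N)$ is a polynomial $T^d_{a,b}$ of degree $2a+b$ in the $c_i(W-V)$, with coefficients $O(d^{3a+2b})$.*

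*Proof.* We have $T^d_{0,0}=1$, so assume $a+b>0$. Apply (2.1) to $W\oplus W'$, where $W'$ has rank $\ell+1$ and Chern classes $y_0=1,y_1,\dots,y_{\ell+1}$. Since
$$e(N\otimes W')=\prod_i(y_{\ell+1}+y_\ell x_i+y_{\ell-1}x_i^2+\cdots),$$
we can take $T^d_{a,b}$ to be the coefficient of $y_{\ell-1}^ay_\ell^by_{\ell+1}^{d-a-b}$ in $\mathrm{Tp}_d^\ell$ after the substitution $c_i\mapsto\sum_jc_{i-j}y_j$. This polynomial does not depend on $n$.

For $n=1$, the variety $\mathcal C_d$ is a point, $N$ has roots $u,2u,\dots,du$, and $c_i=u^i$. Hence the coefficients of $T^d_{a,b}$ sum to
$$m_{a,b}(1,2,\dots,d)\le d^{3a+2b}.$$

By (2.1) with $V$ trivial, every monomial of $\mathrm{Tp}_d^\ell$ has at most $d$ factors. Only those of excess at most 13 contribute to $T^d_{a,b}$, and their number is bounded independently of $d$ and $\ell$. Each contributes its coefficient times a polynomial with nonnegative coefficients of sum at most $d^{a+b}$. The negative contributions therefore total $O(d^{1+a+b})$, which is $O(d^{3a+2b})$. The sum rule then bounds the positive contributions. ∎

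## 3. Curves of genus 12

### 3.1. Cone points

A *cone point* of a curve is a point where it is defined in $\mathbb C^4$ by three equations of order two whose quadratic parts $Q=(Q_1,Q_2,Q_3)$ form a regular sequence. We write $\Gamma_Q\subset\mathbb P^3$ for the length 8 scheme $Q=0$.

**Lemma 3.** *Let $C$ be an integral projective curve of arithmetic genus $12$, with a cone point $p$ and a smooth point $\infty$.*

*(a) $C$ is rational and smooth away from $p$. The coordinate ring of $C\setminus\infty$ is*
$$\mathbb C+\{\varphi v+\varphi^2\kappa(v):v\in V\}+\varphi^2V^2+\varphi^3\mathbb C[z].\tag{3.1}$$
*Here $\varphi$ is monic of degree $8$, and $R=\mathbb C[z]/(\varphi)$ is represented by polynomials of degree less than $8$. The four-dimensional subspace $V\subset R$ embeds $\operatorname{Spec}R$ as $\Gamma_Q$, the subspace $V^2\subset R$ is spanned by products, and $\kappa:V\to R$ is linear. Conversely, all such data define a curve of genus $12$ with a cone point.*

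*(b) If $\Gamma_Q$ is reduced, there are local parameters $\tau=(\tau_1,\dots,\tau_8)$ on the eight branches such that*
$$\widehat{\mathcal O}_{C,p}=\mathbb C\oplus\tau V\oplus\tau^2V^2\oplus\tau^3R[[\tau]].$$
*In particular, the germ $(C,p)$ is isomorphic to the cone $Q=0$.*

*Proof.* (a) The associated graded ring $\mathbb C[x]/(Q)$ has Hilbert function $1,4,7,8,8,\dots$. Let $\widetilde{\mathcal O}$ be the normalization of the local ring and $\delta$ its delta invariant. The ideal $\mathfrak m\widetilde{\mathcal O}=\varphi\widetilde{\mathcal O}$ has colength 8. For $k\ge3$, the subspaces $\mathfrak m^k\subset\varphi^k\widetilde{\mathcal O}$ have codimensions $\delta+8k-12$ and $8k$ in $\widetilde{\mathcal O}$. So $\delta\ge12$.

As the genus is 12, equality holds, and $C$ is rational with no other singularity. The map $\mathbb C[x]/(Q)\to\bigoplus_k\varphi^kR$ is bijective in degrees at least 3. It is therefore injective, since its source is Cohen–Macaulay. This gives (3.1). Conversely, (3.1) has codimension 12 in $\mathbb C[z]$ and associated graded ring $\mathbb C[x]/(Q)$.

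(b) Now $R=\mathbb C^8$. In $R[[\varphi]]$ the generators have the form $\varphi v+\varphi^2\kappa'(v)+\cdots$. By Cayley–Bacharach, the product pairing $R\times R\to R/V^2\cong\mathbb C$ is nondegenerate. So there is $c\in R$ with $\kappa'(v)\equiv cv \pmod{V^2}$ for all $v\in V$. Take $\tau=\varphi+c\varphi^2$. ∎

### 3.2. The family

Consider integral projective local complete intersection curves $C$ of genus 12, with a smooth point $\infty$. We impose the open condition that every point either has embedding dimension at most 3 or is a cone point.

To obtain a fine moduli space, add a linear injection $\iota:H^0(C,\mathcal O(25\infty))\to\mathbb C^{100}$. The triples $(C,\infty,\iota)$ form a smooth irreducible quasi-projective variety $U_0$. Let $q:U\to U_0$ be the universal curve with $\infty$ removed. A point of $U$ is a quadruple $(C,\infty,\iota,p)$, where $p$ may be singular. From now on $n=\dim U$.

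In the degrees we use, $U$ has the same cohomology and Chow groups as the stack of triples $(C,\infty,p)$ [EG]. So classes on $U$ can be restricted equivariantly to a triple with a $\mathbb C^*$-action.

Deformations of such curves are unobstructed and have no local-to-global obstructions. Hence $q$ is a versal deformation of every singular point, and its jets are transverse to the contact orbits.

Let $\Sigma\subset U$ be the locus where $p$ is a cone point. It is closed and smooth of codimension 12, with normal bundle $\operatorname{Hom}(\ker dq,\operatorname{coker}dq)$. Let $\Sigma'\supset\Sigma$ be the locus where $C$ has a cone point. It has codimension 11.

Put $D=d+1$. Let $\rho:\widetilde Z_D\to U$ be the closure, in the relative Hilbert scheme, of the family of divisors $Dp$ on smooth curves. By transversality, $\widetilde Z_D$ is the pullback along the jets of $q$ of the variety $\mathcal Z(W)$ with $\dim W=n-1$. This has two consequences.

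* The fibre of $\rho$ consists of all subschemes of $C$ that belong to $\mathcal C_d$ at $p$. It depends only on the germ $(C,p)$.
* By Lemma 2, for tame $d$ and $2a+b\le13$,
$$\rho_*\big(m_{a,b}(N)\cap[\widetilde Z_D]\big)=O(d^{3a+2b})\quad\text{in }H^*(U).\tag{3.2}$$

### 3.3. The Abel–Jacobi section

Rank one torsion-free sheaves of degree zero form a projective scheme over $U$ [AK]. Let $\pi:\bar J\to U$ be the closure in it of the Jacobians of the smooth curves. Let $\mathcal P$ be the universal sheaf, trivialized along $\infty$. Define
$$\mathsf T=\mathcal O(\infty)|_\infty,\qquad t=c_1(\mathsf T),\qquad \mathcal E=-R\Gamma\big(C,\mathcal P(11\infty)\big),\qquad\gamma=m_{3,7}(\mathcal E).$$
The virtual bundle $\mathcal E$ has rank zero. In terms of its Chern classes,
$$\gamma=c_{10}c_3-9c_{11}c_2+44c_{12}c_1-156c_{13}.\tag{3.3}$$
Over the smooth curves let $P=\mathcal O(\infty-p)$, and let $Z_D\subset\bar J$ be the closure of the section $DP$. The map $I\mapsto I(D\infty)$ is a birational morphism $\widetilde Z_D\to Z_D$.

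**Proposition 4.** *For tame $d$ we have $\pi_*(\gamma\cap[Z_D])=O(D^{23})$.*

*Proof.* On $\widetilde Z_D$ we have $\mathcal P=I(D\infty)\otimes\mathsf T^{-D}$. Twisting $0\to I\to\mathcal O\to\mathcal O/I\to0$ by $(D+11)\infty$ gives
$$\mathcal E=\mathsf T^{-D}\otimes\Big(N+H^1(C,\mathcal O)-\sum_{k=1}^{D+11}\mathsf T^k\Big).$$

Call a series in $s,r$ *bounded* if its coefficient of $r^as^b$ is $O(d^{3a+2b})$ whenever $2a+b\le13$. If $x=O(d)$, then $sx+rx^2$ is $1/d$ times a bounded series. So a product of $O(d)$ factors $(1+sx+rx^2)^{\pm1}$ is bounded. This covers every factor of $\Phi(\mathcal E)$ except the one involving $N$.

For that factor, put $\chi=1-sDt+rD^2t^2$. Then
$$\Phi(N\otimes\mathsf T^{-D};s,r)=\chi^d\,\Phi\Big(N;\frac{s-2rDt}{\chi},\frac r\chi\Big),$$
and its pushforward is bounded by (3.2). Take the coefficient of $r^3s^7$. ∎

Theorem 1 follows from Proposition 4 and the next theorem, whose proof occupies the rest of the paper.

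**Theorem 5.** *The limit $\lim_{D\to\infty}D^{-24}\pi_*(\gamma\cap[Z_D])$ exists in $H^{26}(U)$ and is nonzero.*

## 4. Equidistribution of the multiples of a section

**Proposition 6.** *Let $B$ be a smooth projective variety of dimension $n=g+r$. Let $J\subset B\times\mathbb P^M$ be an irreducible closed subvariety, with hyperplane class $H$. Suppose that $\pi:J\to B$ is flat, and is an abelian scheme of relative dimension $g$ over a dense open set $B^\circ$. Let $P$ be a section over $B^\circ$, and let $Z_D$ be the closure of $DP$.*

*(i) We have $\pi_*(H^i\cap[Z_D])=O(D^{2i})$.*

*(ii) There is $\Theta\in H^{2g}(B)$ such that, for all $k\ge0$ and $\xi\in H^{2g+2k}(J)$,*
$$\lim_{D\to\infty}D^{-2g}\pi_*(\xi\cap[Z_D])=\pi_*(\xi\cap[J])\cdot\Theta .$$

*Proof.* **Step 1: compact subsets of $B^\circ$.** Locally on $B^\circ$ there are Betti coordinates $y$, which identify each fibre with the group $(\mathbb R/\mathbb Z)^{2g}$. The form $\nu=dy_1\wedge\dots\wedge dy_{2g}$, oriented positively on the fibres, is globally defined. For a compactly supported smooth $2n$-form $\psi$ on $J^\circ=\pi^{-1}B^\circ$,
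$$D^{-2g}\int_{Z_D}\psi\longrightarrow\int_{B^\circ}\pi_*\psi\wedge P^*\nu.\tag{4.1}$$

Indeed, on $Z_D$ we have $y=D\,y(P)$, so only the terms of $\psi$ containing every $dy_j$ survive. Expand their coefficients in Fourier series in $y$. The constant terms give the right side. The others tend to zero by the Riemann–Lebesgue lemma, because $y(P)$ is a submersion wherever $P^*\nu\ne0$.

**Step 2: no mass escapes.** Let $\omega$ be the Fubini–Study form. On $J^\circ$, the symmetric bundle $\mathcal L=\mathcal O(1)\otimes[-1]^*\mathcal O(1)$ has curvature $\eta=\omega+[-1]^*\omega$.

Shrink $B^\circ$ so that $[2]^*\mathcal L\cong\mathcal L^4$ and $B^\circ=\{s\ne0\}$, where $s$ is a section of a very ample bundle. Give that bundle a Fubini–Study metric, with curvature $\alpha$, scaled so that $\varrho=-\log\|s\|^2\ge1$. Then $dd^c\varrho=\alpha$ on $B^\circ$.

The ratio of the metrics on $[2]^*\mathcal L$ and $\mathcal L^4$ is positive, continuous and semialgebraic. By the Łojasiewicz inequality its logarithm is $O(\varrho)$. Tate's telescoping series then gives a function $u=O(\varrho)$ such that $\hat\eta=\eta+dd^cu$ is the curvature of the canonical metric. This is the Betti form: it is smooth, semipositive and constant in Betti coordinates (see [DGH, §2]). In particular, $[D]^*\hat\eta=D^2\hat\eta$ and $\hat\eta^g=(\pi_*\eta^g)\,\nu$.

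Put $\theta=P^*\hat\eta$ and $\eta_D=(DP)^*\eta$. Then
$$D^2\theta=\eta_D+dd^cu_D,\qquad |u_D|\le C\varrho,$$
with $C$ independent of $D$.

Suppose that $\zeta$ and $\zeta'=\zeta+dd^cw$ are closed semipositive forms on $B^\circ$, with $w\to+\infty$ at the boundary. Stokes' theorem on the sublevel sets of $w$ gives $\int\zeta^i\alpha^{n-i}\le\int\zeta'^i\alpha^{n-i}$. Taking $w=(C+1)\varrho-u_1$ shows that every $\int\theta^i\alpha^{n-i}$ is finite. Taking $w=(C+1)\varrho+u_D$ then gives
$$\int_{B^\circ}\eta_D^i\alpha^{n-i}\le D^{2i}\int_{B^\circ}\theta^i\alpha^{n-i}+O(D^{2i-2}).\tag{4.2}$$
This proves (i).

By (4.1), the measures $D^{-2g}(\eta_D+\alpha)^g\alpha^r$ converge to $\theta^g\alpha^r$ against compactly supported functions. By (4.2), their total masses converge as well. So their mass outside a large compact subset of $B^\circ$ is uniformly small.

**Step 3: a good representative of $\xi$.** Represent $\xi$ by a closed form near $J$ in $B\times\mathbb P^M$. We claim that all its terms can be taken to have degree at least $2k$ in the differentials of $B$.

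Otherwise, its component of lowest base degree is closed in the $\mathbb P^M$ direction and has degree greater than $2g$ in that direction. Each fibre $J_b$ has dimension $g$, so it has arbitrarily small neighbourhoods with no cohomology above degree $2g$. Locally on $B$, the component therefore has a smooth family of primitives. Patch these by a partition of unity on $B$ and subtract the total differential of the result. This raises the lowest base degree, and the claim follows by induction.

Let $\psi$ be a closed form of degree $2r-2k$ on $B$. Every term of $\xi\wedge\psi$ has base degree at least $2r$. Diagonalizing $\omega$ with respect to $\alpha$ on $Z_D$ gives
$$|\xi\wedge\psi|\le C'(\omega+\alpha)^g\alpha^r .$$
By Step 2, formula (4.1) therefore holds for $\xi\wedge\psi$.

The fibre integral $\pi_*\xi$ is a continuous closed form on all of $B$, because integration over the cycles of a flat projective family is continuous. The form $P^*\nu$ is closed and positive with finite mass. By the Skoda–El Mir theorem [De, Ch. III], its extension by zero is a closed current. Let $\Theta$ be its class. Approximating $\pi_*\xi$ uniformly by smooth closed forms in its class gives
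$$\int_{B^\circ}\pi_*\xi\wedge\psi\wedge P^*\nu=[\pi_*\xi]\cdot[\psi]\cdot\Theta .$$
This proves (ii). ∎

## 5. Localization at the cone points

We return to $\pi:\bar J\to U$.

**Lemma 7.** *We have $\pi_*(\gamma\cap[\bar J])=0$ in $A^1(U)$.*

*Proof.* The partition $(2^31^7)$ has ten parts. So $\gamma$ is a combination of products $\prod_j\mathrm{ch}_{k_j}(\mathcal E)$ with $\sum k_j=13$ and at most ten factors. For each such product, $\sum(k_j+1)\le23$.

Over the smooth curves, $[2]^*\mathcal P=\mathcal P^2$. By Grothendieck–Riemann–Roch, $\mathrm{ch}_k(\mathcal E)$ is a sum of eigenvectors of $[2]^*$ with eigenvalues $2^w$, where $w\le k+1$. Since $\pi_*[2]^*=2^{24}\pi_*$, the class $\pi_*\gamma$ vanishes there.

So $\pi_*\gamma$ is a multiple of the divisor $\Delta$ of singular curves. This divisor is irreducible, being the closure of the locus of one-nodal curves.

Restrict equivariantly to the curve $y^2=x^{25}$, with $p$ at the cusp. There $\Delta$ is nonzero, because the discriminant of this singularity has nonzero weight. Multiplication by $x$ defines a map $\mathsf T^2\otimes\mathcal P(9\infty)\to\mathcal P(11\infty)$. The sections of its cokernel form a rank two bundle $\mathcal K$, and
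$$\mathcal K=(\mathsf T^2-1)\mathcal E+\mathsf T^{12}+\mathsf T^{13}.$$
Thus $c_1(\mathcal K)=25t$, and $c_2(\mathcal K)$ has degree one in $c_1(\mathcal E)$.

After inverting $t$, each $\mathrm{ch}_k(\mathcal E)$ is therefore a polynomial in $c_1(\mathcal E)$ of degree at most $(k+1)/2$, with coefficients in $\mathbb Q[t^{\pm1}]$. So $\gamma$ has degree at most 11 in $c_1(\mathcal E)$, and its integral over the 12-dimensional fibre class vanishes. The multiple of $\Delta$ is zero. ∎

For a fixed curve $C$, let $W_k$ be the set of degree zero sheaves $\mathcal F$ with $H^0(\mathcal F(k\infty))\ne0$. Since $C$ is Gorenstein, $W_k$ is the image of $\operatorname{Hilb}^k(C)$ under $I\mapsto I^\vee(-k\infty)$. It is a degeneracy locus of expected codimension $12-k$, with Thom–Porteous class $c_{12-k}(\mathcal E)$.

**Lemma 8.** *Let $u\in U$.*

*(a) Every irreducible closed $13$-dimensional subvariety $A\subset\bar J_u$ satisfies $\int_A\gamma\ge0$. The inequality is strict if and only if $A$ meets $W_2$, and this forces $u\in\Sigma'$.*

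*(b) If $u\in\Sigma'$, then $\bar J_u$ contains an irreducible subvariety of dimension at least $13$ that meets $W_2$.*

*Proof.* (a) The set $W_{-1}$ is empty, $W_0$ is a point, and $\dim W_1\le1$. So $c_j(\mathcal E)\cap[A]=0$ for $j=11,12,13$. By (3.3), $\int_A\gamma=\int_Ac_{10}c_3$, which vanishes if $A$ misses $W_2$.

Suppose that $A$ meets $W_2$. Every component of the intersection has dimension at least 3. The only component of $\operatorname{Hilb}^2(C)$ that can have dimension greater than 2 is the $\mathbb P^3$ of tangent directions at a cone point. So $u\in\Sigma'$, and $c_{10}\cap[A]$ is a positive multiple of the image of this $\mathbb P^3$ [Fu, Thm. 14.4].

On this $\mathbb P^3$, the bundle $I^\vee/\mathcal O$ is dual to $\mathcal O/I\cong\mathcal O\oplus\mathcal O(1)$. Hence $c(\mathcal E)=c(\mathcal O(-1))^{-1}$ and $\int_{\mathbb P^3}c_3(\mathcal E)=1$.

(b) Take a length two subscheme at the cone point together with 21 smooth points. These subschemes form an irreducible family of dimension 24. They are limits of divisors on smooth curves, by the description of the fibres of $\widetilde Z_2$ in §3.2. Duality preserves flat families of torsion-free sheaves on Gorenstein curves, so the sheaves $I^\vee(-23\infty)$ lie in $\bar J_u$.

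By Riemann–Roch, the fibres of $I\mapsto I^\vee(-23\infty)$ have dimension 11. So the image has dimension at least 13. Placing all 21 points at $\infty$ shows that it meets $W_2$. ∎

Choose projective compactifications $\hat J\to\hat U$ of $\bar J\to U$ such that $\mathcal E$ extends as a virtual bundle. This can be done by writing $\mathcal E$ as a difference of bundles and closing up graphs of maps to Grassmannians. Let $H$ be a very ample class on $\hat J$.

By flattening [RG] and resolution, there is a birational morphism $\beta:B\to\hat U$, with $B$ smooth and projective, such that the strict transform $J\subset\hat J\times_{\hat U}B$ is flat over $B$. Write $\pi':J\to B$ for the projection. By Lemma 7, over $\beta^{-1}U$ we have
$$\pi'_*(\gamma\cap[J])=-F$$
for a $\beta$-exceptional $\mathbb Q$-divisor $F$.

**Lemma 9.** *The divisor $F$ is effective, with support $\beta^{-1}\Sigma'$.*

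*Proof.* Let $\Gamma\subset\beta^{-1}(u)$ be an irreducible curve. Then $-F\cdot\Gamma$ is the integral of $\gamma$ over the pushforward of $[J|_\Gamma]$ to $\bar J_u$. By Lemma 8 this number is nonnegative, and it is zero when $u\notin\Sigma'$.

The negativity lemma [KM, Lemma 3.39] shows that $F$ is effective and vanishes outside $\beta^{-1}\Sigma'$. It also shows that $F$ contains every fibre of $\beta$ that it meets.

Let $u\in\Sigma'$. By Lemma 8(b), some irreducible component of $J|_{\beta^{-1}(u)}$ has an image in $\bar J_u$ that meets $W_2$ and has dimension at least 13. In this component choose a point $x$ mapping into $W_2$, and a point $x'$ mapping outside the 12-dimensional set $J_{\pi'(x)}$. Join them by an irreducible curve, and let $\Gamma$ be its image in $B$.

By flatness, a component of $J|_\Gamma$ containing that curve has dimension 13. Its image in $\bar J_u$ contains a 12-dimensional part of $J_{\pi'(x)}$ and a point outside $J_{\pi'(x)}$. So the image has dimension 13, and it meets $W_2$. Thus $F\cdot\Gamma<0$, and $F$ meets $\beta^{-1}(u)$. ∎

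Replace $F$ by a positive integral multiple. Let $Z'_D\subset J$ be the closure of $DP$, and let $\partial_D$ be the pushforward to $\bar J$ of $\pi'^*F\cdot Z'_D$. This is an effective cycle of dimension $n-1$ on $Z_D$, lying over $\Sigma'$. Over $\Sigma'\setminus\Sigma$ the point $p$ is smooth, so $Z_D$ is a section there. By dimension, $\partial_D$ lies over $\Sigma$.

Cut $\partial_D$ by twelve general hyperplanes and push forward. This gives an effective divisor
$$S_D=\pi_*(H_1\cdots H_{12}\cdot\partial_D)\quad\text{on }\Sigma .$$
Apply Proposition 6(ii) to $\gamma$ and to $H^{12}$. Writing $i:\Sigma\hookrightarrow U$, we obtain
$$\lim D^{-24}\pi_*(\gamma\cap[Z_D])=-C_0\lim D^{-24}i_*[S_D]\tag{5.1}$$
for a constant $C_0>0$. Both limits exist and are multiples of $\beta_*(F\cdot\Theta)$.

Now apply Proposition 6(i) to $H^{11}$. Intersect with the closure of $F$ and with the $(n-12)$th power of an ample class on $\hat U$. This shows that the fibre of $\partial_D$ over a general point $u\in\Sigma$ satisfies
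$$\deg_H(\partial_D)_u=O(D^{22}).\tag{5.2}$$

## 6. The divisors $S_D$ are large

**Proposition 10.** *There are a prime divisor $\Sigma_1\subset\Sigma$ and a constant $c>0$ such that, for all large $D$, the coefficient of $\Sigma_1$ in $S_D$ is at least $cD^{24}$.*

*Proof.* **Step 1: a nodal curve of genus five.** In $\mathbb P^4$, with coordinates $a_1,\dots,a_4,w$, consider the quadrics
$$q_1=a_1a_3,\qquad q_2=a_2a_4,\qquad q_3=w^2-\sum a_i^2+2(a_1a_2+a_2a_3+a_3a_4-a_4a_1).$$
They cut out eight lines with twelve nodes. At a node $v$, exactly one combination $\sum b_jq_j$ is singular, up to scale. Under a first-order deformation $\dot q$, the smoothing parameter of the node changes by a nonzero multiple of $\sum b_j\dot q_j(v)$.

| Nodes | Singular combination | Dimension of their linear span |
|---|---|---|
| $e_2\pm e_w,\ e_4\pm e_w$ | $q_1$ | 3 |
| $e_1\pm e_w,\ e_3\pm e_w$ | $q_2$ | 3 |
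| $e_1+e_2,\ e_2+e_3,\ e_3+e_4,\ e_4-e_1$ | one with $b_3\ne0$ | 4 |

The four points in each row impose independent conditions on quadrics. So the twelve smoothing parameters have independent differentials.

Choose a general hyperplane at infinity, and write the affine equations as $Q(x)+Lx+b=0$ with $x\in\mathbb C^4$. Deformations that fix $Q$ are linear forms times the equation of this hyperplane. On these deformations the twelve differentials have rank $3+3+4=10$. The rank is still 10 if we omit the node $e_2+e_w$.

Smooth that node and keep the others. We obtain a curve $X$ consisting of six lines and a conic, with eleven nodes. Such curves form a smooth 34-dimensional locus in the 45-dimensional space of triples $(Q,L,b)$.

For fixed $Q$, the eleven differentials have rank at least 10 by semicontinuity. They have rank at most 10, because translations and dilations give a five-dimensional kernel in the 15-dimensional space of pairs $(L,b)$. So the projection of our locus to the 30-dimensional space $\mathbb N$ of triples $Q$ has rank 29.

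An irreducible component of the locus therefore dominates a hypersurface $\mathbb N_1\subset\mathbb N$, which is invariant under $GL_4\times GL_3$. Let $\Sigma_1\subset\Sigma$ be a component of the locus where $Q\in\mathbb N_1$. It is nonempty by Lemma 3. By versality it is a divisor, and its general point gives a general $Q\in\mathbb N_1$.

**Step 2: reduction to counting arcs.** Let $K\subset\bar J$ be the closure of $\operatorname{Pic}^0|_{\Sigma_1}$. It has dimension $n-1$. It suffices to bound its coefficient in $\partial_D$ from below.

Let $h$ be a very general local section of the ideal $\mathcal I_\Sigma$. By Lemma 9, a fixed power of $\mathcal O(-F)$ is contained in $\mathcal I_\Sigma\mathcal O_B$. Each of the finitely many valuations of $Z_D$ centred at $K$ takes the same value on $h$ as on $\mathcal I_\Sigma$. So the coefficient of $K$ in $\partial_D$ is at least a fixed positive multiple of $\operatorname{ord}_K(h|_{Z_D})$. We take this order to be zero if $K\not\subset Z_D$.

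Take a very general point $u\in\Sigma_1$ and a curve $X$ as in Step 1 with the same $Q$. Let $Q_\sigma$ be a line in $\mathbb N$ transverse to $\mathbb N_1$ at $Q$. Consider the germs $Q_\sigma(x)+Lx=0$, marked at the origin, over the 13-dimensional germ $Y=\{(\sigma,L)\}$.

By Lemma 3(b) and versality, this family is induced by a map $Y\to U$ through $u$. The preimage of $\Sigma_1$ is the reduced point $\sigma=L=0$. So $Y$ is a transversal to $\Sigma_1$.

Choose a section $\mathcal L_0$ of $\operatorname{Pic}^0$ over $Y$ through a very general point of $K$. At that point, its graph meets $Z_D\cdot\{h=0\}$ with multiplicity $\operatorname{ord}_K(h|_{Z_D})$. Computing this intersection in the other order gives
$$\operatorname{ord}_K(h|_{Z_D})\ge\sum\operatorname{ord}(h).\tag{6.1}$$
The sum runs over the curve branches in $Y$ through the origin whose general point is a smooth curve with $DP=\mathcal L_0$.

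**Step 3: a nodal model.** On the 16-dimensional space of triples $(\sigma,L,b)$, the smoothing parameters $\delta_1,\dots,\delta_{11}$ of $X$ have independent differentials. Choose an affine slice through $X$ transverse to the translations and dilations. The $\delta_j$ are local coordinates on it. Write $X_\delta$ for the corresponding curves.

Near one of the two points at infinity of the conic, parametrize $X_\delta$ as $[\xi(\delta,w):w]$, with one coordinate of $\xi$ equal to 1. Here $w=0$ now denotes the hyperplane at infinity. Put $\varepsilon=\varepsilon_1\varepsilon_2$, and consider the marked curves
$$Q_\sigma(x)+\varepsilon Lx+\varepsilon^2b=0,\qquad p=\varepsilon_1\,\xi(\delta,\varepsilon_2).$$
Translating $p$ to the origin defines a map
$$\widetilde Y=\{(\delta_1,\dots,\delta_{11},\varepsilon_1,\varepsilon_2)\}\longrightarrow Y.$$
The pullback of $h$ is divisible by $\varepsilon_1$, since the linear part of the equations at $p$ is. Away from $\varepsilon=0$, the fibres of this map have bounded cardinality, because the action map of the translations and dilations on the slice is algebraic and étale.

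Pull back the family of genus 12 curves to $\widetilde Y$. Blow up the ideal $(x,\varepsilon)$, and then insert a rational bridge at the node through which $p$ passes. The result is a family of nodal curves. Its central fibre has nine rational components:

* the seven components of $X$;
* the normalization of $C_u$, which contains $\infty$ and which we call the outer component;
* the bridge, which contains $p$.

Its dual graph $G$ has twenty edges. Eleven are the nodes of $X$, with parameters $\delta_j$. Seven *legs*, with parameter $\varepsilon_1\varepsilon_2$, join the seven components of $X$ to the outer component. The bridge meets the outer component with parameter $\varepsilon_1$, and the conic with parameter $\varepsilon_2$. The generalized Jacobian of the central fibre is $H^1(G,\mathbb C^*)\cong(\mathbb C^*)^{12}$.

**Step 4: flows.** A vector $\lambda\in\mathbb R^{13}$ of weights on the coordinates of $\widetilde Y$ assigns a length $\lambda_e$ to each edge of $G$. Let $\phi$ be a flow on $G$ from the bridge to the outer component. Define the $12\times13$ matrix
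$$A(\phi):\mathbb R^{13}\to H^1(G,\mathbb R),\qquad\lambda\mapsto[(\phi_e\lambda_e)_e].$$
It is linear in $\phi$. A vector $\lambda$ lies in its kernel exactly when the numbers $\phi_e\lambda_e$ are the differences of a potential on the vertices.

We claim that for some $\phi$ this kernel is a line spanned by a positive vector. Give the outer component potential 0. Give the components of $X$ distinct positive potentials that decrease with distance from the conic in the dual graph of $X$. Give each leg length 1, which determines its current.

Working upward from the lowest vertex, put positive downward currents on the edges of $X$ so that current is conserved at each line. Conservation at the conic then determines a positive current from the bridge to the conic. Give both edges at the bridge length $1/2$. This determines the potential of the bridge, the current on its other edge, and a positive length for every edge of $X$. So the kernel contains a positive vector.

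Suppose that a kernel vector gives the legs length zero. Then the potential vanishes on $X$, so the eleven edges of $X$ have length zero. The two edges at the bridge satisfy $\lambda_1+\lambda_2=0$ and $\phi_1\lambda_1=\phi_2\lambda_2$, so they also have length zero. This proves the claim.

The claim persists on an open subset of the 12-dimensional affine space of flows of total value 1. Let $M(\phi)$ be the absolute value of the minor of $A(\phi)$ omitting the column of $\varepsilon_1$. It is homogeneous of degree 12 and nonzero on this subset. Hence, for large $D$, there are at least $c'D^{12}$ integer flows $\phi$ of total value $D$ that satisfy the claim and have $M(\phi)\ge c'D^{12}$.

**Step 5: the arcs.** Fix such an integer flow. Let $\lambda$ be the primitive positive integer vector in the kernel of $A(\phi)$, and let $f$ be the corresponding integer potential. Choose a subtorus $\mathbb T\subset(\mathbb C^*)^{13}$ complementary to $s\mapsto s^\lambda$. Pull the nodal family back along $(s,a)\mapsto a\,s^\lambda$, where $a\in\mathbb T$ and $s$ is small. The node $e$ now has equation $xy=a_es^{\lambda_e}$.

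There is a vertical Cartier divisor with equation $s^{f(v)}$ along each component $v$. At a node it is generated by
$$s^{f(v)}x^{\phi_e}=a_e^{\phi_e}\,s^{f(v')}y^{-\phi_e},$$
where $v$ is the lower endpoint and $v'$ the higher. Twisting $DP$ by this divisor, with the appropriate sign, gives degree zero on every component.

So $DP$ extends across $s=0$ as a section of the generalized Jacobian. By the displayed gluing constants, its restriction to $s=0$ is a translate of the homomorphism $\mathbb T\to H^1(G,\mathbb C^*)$ with matrix $\pm A(\phi)$. This is an isogeny of degree $M(\phi)/\lambda_{\varepsilon_1}$.

The pullback of $\mathcal L_0$ is constant on $s=0$. By the implicit function theorem, the equation $DP=\mathcal L_0$ has $M(\phi)/\lambda_{\varepsilon_1}$ solution arcs transverse to $s=0$. On each of them $\operatorname{ord}(h)\ge\lambda_{\varepsilon_1}$.

Different flows give different arcs, since positive edge lengths determine the harmonic flow of total value $D$. As $\widetilde Y\to Y$ has bounded fibres away from $\varepsilon=0$, the right side of (6.1) is at least a fixed positive multiple of $\sum_\phi M(\phi)\ge c'^2D^{24}$. ∎

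## 7. The limit is nonzero

Since $\Sigma$ is not compact, a large effective divisor could still have a small cohomology class. We exclude this by restricting to a monomial curve.

### 7.1. A linear parametrization of $\Sigma$

Let $\mathbb V$ be the vector space of tuples $(a_0,a_1,a_2,\kappa,\iota)$ of the following kind.

* $a_0$ and $a_1$ are cubic forms in $x_0,\dots,x_3$, and $a_2$ is a quadratic form.
* $\kappa$ is a linear map from linear forms to polynomials in $z$ of degree less than 8.
* $\iota$ is a linear map $\mathbb C[z]_{\le25}\to\mathbb C^{100}$.

Let $\mathbb X\subset\mathbb N\oplus\mathbb V$ be the open set where $\Gamma_Q$ is finite, $a_0$ and $a_2$ vanish nowhere on it, and $z=a_1/a_0$ generates its coordinate ring $R$. Let $\varphi$ be the characteristic polynomial of $z$, and let $V\subset R$ consist of the elements $xa_2/a_0$ with $x$ linear. Then (3.1) defines a family of curves over $\mathbb X$.

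Let $\mathbb X'\subset\mathbb X$ be the set where $\iota$ is injective on $H^0(\mathcal O(25\infty))$. Its complement has codimension 87. We obtain a morphism $f:\mathbb X'\to\Sigma$. It is surjective by Lemma 3, since cubics surject onto $H^0(\Gamma_Q,\mathcal O(3))$.

The group $SL_4\times SL_3\times(\mathbb C^*)^4$ acts linearly on $\mathbb N\oplus\mathbb V$ and leaves $f$ invariant. The torus rescales $Q,a_0,a_1,a_2$, and transports $\kappa$ and $\iota$ along the resulting rescalings of $z$ and $V$.

Consider the point $o\in\mathbb X$ given by
$$Q=(x_1^2-x_0x_2,\ x_2^2-x_0x_3,\ x_3^2),\qquad(a_0,a_1,a_2)=(x_0^3,\ x_0^2x_1,\ x_0^2),\qquad\kappa=\iota=0 .$$
Its curve has coordinate ring $\mathbb C[z^8,z^9,z^{10},z^{12}]$.

This point is fixed by a one-parameter subgroup $\mu$, defined as follows. In $SL_4$, give the $x_i$ the weights $(-21,-9,3,27)$. The three quadrics then have weights $(-18,6,54)$. The weights $(32,8,-40)$ in $SL_3$ make all three equal to 14. Finally, use the weights $(-14,63,51,42)$ in the torus. The subgroup $\mu$ rescales $z$ nontrivially.

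In the degrees we need, we get a multiplicative map
$$\operatorname{wt}:H^{2k}(\Sigma)\to H^{2k}_\mu(\mathbb X')\cong H^{2k}_\mu(\mathbb X)\to H^{2k}_\mu(o)=\mathbb R .$$
The Euler class of the normal bundle of $\Sigma$ has nonzero weight, because the degrees $8,9,10,12$ of the generators differ from the degrees $18,20,24$ of the equations. By (5.1) and the self-intersection formula, Theorem 5 will follow if, for some $c''>0$,
$$|\operatorname{wt}[S_D]|\ge c''D^{24}\quad\text{for all large }D.\tag{7.1}$$

Let $\Psi_D$ be a polynomial on $\mathbb N\oplus\mathbb V$ defining the closure of the divisor $f^*S_D$. It is invariant under $SL_4\times SL_3$ and is an eigenvector of the torus. Its $\mu$-weight is $\pm\operatorname{wt}[S_D]$, so
$$|\operatorname{wt}[S_D]|=14\deg_Q\Psi_D+O(\deg_{\mathbb V}\Psi_D).$$
By Proposition 10, the total degree of $\Psi_D$ is at least $cD^{24}$. So (7.1) follows from the next lemma.

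### 7.2. The degree in the auxiliary variables

**Lemma 11.** *We have $\deg_{\mathbb V}\Psi_D=O(D^{23})$.*

*Proof.* Fix a very general $Q$ and a very general line in $\{Q\}\times\mathbb V$. Let $\Lambda$ be its intersection with $\mathbb X'$. We must bound the degree of $f^*S_D$ on $\Lambda$.

By Lemma 3(b), all the germs $(C,p)$ over $\Lambda$ are isomorphic. So the fibres of $\widetilde Z_D$ over $\Lambda$ are copies of one variety $\mathcal Z$. Its dimension is at most 11, since $\widetilde Z_D$ is irreducible of dimension $n$ and $f(\Lambda)$ contains a general point of $\Sigma$.

A component of $\partial_D$ that does not dominate $\Sigma$ has fibres of dimension at least 12, so its image misses $f(\Lambda)$. The other components pull back to an effective 12-dimensional cycle over $\Lambda$. By Bézout's theorem it suffices to bound the degree of that cycle. By (5.2), it is enough to show that each of its components has degree $O(D)$ times the degree of its general fibre.

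The roots $z_1,\dots,z_8$ of $\varphi$ are rational functions of $s\in\Lambda$. Choose the parameters $\tau_i$ of Lemma 3(b) rationally in $s$, and rescale them so that $V\subset R=\mathbb C^8$ is constant. Shrink $\Lambda$ so that these choices are regular. None of this depends on $D$.

Let $\mathcal Y$ be the variety of $\widehat{\mathcal O}_{C,p}$-submodules $I_0\subset R[[\tau]]$ that generate the unit ideal of $R[[\tau]]$. They contain $\tau^3R[[\tau]]$, so $\mathcal Y$ lies in a finite union of Grassmannians of $\mathbb C^{24}$.

The polynomials in $z$ that lie in $I_0$ define a sheaf on $C\setminus\infty$. Extend it across $\infty$ with degree zero. This defines a morphism $j$ from $\mathcal Y\times\Lambda$ to the compactified Picard scheme over $\Lambda$. It is injective on each Grassmannian, because the units of $\mathbb C[z]$ are constants. A fixed injective morphism changes the degrees of subvarieties by bounded factors, since it and its inverse are given piecewise by rational functions of bounded degree.

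On a dense open subset of a component of $\mathcal Z$, the ideals have the form
$$(\tau_1^{m_1},\dots,\tau_8^{m_8})\,I_0,\qquad I_0\in\mathcal Z_0\subset\mathcal Y,$$
with fixed $m_i\ge0$ and $\sum m_i\le D+12$. Dividing by $\prod(z-z_i)^{m_i}$ shows that the corresponding point of $\bar J$ is $j(g(s)I_0,s)$, where
$$g=\prod_ig_i^{m_i},\qquad g_i=\frac{(1,\dots,\tau_i,\dots,1)}{z-z_i}\in\big(R[[\tau]]/\tau^3\big)^\times .$$

The $g_i$ are fixed rational functions of $s$. So $g(s)$ acts on Plücker coordinates by a matrix of degree $O(D)$ in $s$. Each $g(s)\mathcal Z_0$ has the same degree as $\mathcal Z_0$, and the variety they sweep out has degree $O(D)\deg\mathcal Z_0$. Applying $j$ gives the required bound. ∎

This proves (7.1), and hence Theorem 5. By Proposition 4, only finitely many $d$ are tame, which is Theorem 1. ∎
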